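# A polynomial bound in Chebyshev's problem via the Erdős–Hooley Delta-function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\in\mathbb Z[X]$ be irreducible of degree $d\geqslant2$. We prove that $f(n)$ has a prime factor larger than $n^{1+c/d^{1000}}$ for a positive proportion of integers $n$, where $c>0$ is absolute. An exponential sum estimate first increases the level of distribution of $f(n)$ by an amount $\delta$ that is exponentially small in a power of $d$. Mean-value bounds for the Delta-function then convert this into a gain of a negative power of $\log(1/\delta)$.

**Keywords:** Largest prime factor, polynomial values, concentration of divisors, roots of congruences.

**2020 Mathematics Subject Classification:** primary 11N32; secondary 11L07, 11N37.

## 1. Introduction and statement of results

Write $P^+(n)$ for the largest prime factor of $n$, and let $f\in\mathbb Z[X]$ be irreducible of degree $d\geqslant2$. Chebyshev's problem asks for lower bounds for
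$$P_f(x):=P^+\Big(\prod_{n\leqslant x}f(n)\Big).$$
One expects $P_f(x)\gg x^d$. After work of Erdős [9] and of Erdős & Schinzel [10], Tenenbaum [21] proved that $P_f(x)>x\exp\{(\log x)^a\}$ for any $a<2-\log4$ and large $x$. His proof uses the Erdős–Hooley function
$$\Delta(n):=\max_{u\in\mathbb R}\big|\{m: m\mid n,\ \mathrm e^u<m\leqslant \mathrm e^{u+1}\}\big|.$$

Bounds of the form $P_f(x)>x^{1+\eta}$ were long confined to small degrees. The first is due to Hooley [17], for $X^2+1$. Heath-Brown [16] obtained $\eta=10^{-303}$ for $X^3+2$, and Ermoshin [11] treated all monic cubics. Dartyge [7] obtained $\eta=10^{-26531}$ for $X^4-X^2+1$, and families of quartics were handled by La Bretèche [4] and by Dartyge & Maynard [8]. Very recently Hu proved a positive-proportion result for each fixed $f$ of degree at least three. This is reported in [12], which gives explicit constants depending only on $d$.

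We show that $\eta$ may be taken to be a fixed negative power of the degree.

**Theorem 1.1.** *There are absolute constants $c,C>0$ such that, for every irreducible $f\in\mathbb Z[X]$ of degree $d\geqslant2$ and all $x\geqslant x_0(f)$,*
$$\big|\{x<n\leqslant 2x: P^+(f(n))>x^{1+c/d^{1000}}\}\big|\geqslant x\exp(-Cd^{16}).$$

We know of no earlier bound for $\eta$ that is polynomial in $1/d$. However, we have had access neither to Hu's proof nor to the explicit values in [12], and we use neither. The exponent $1000$ has not been optimized, and we claim no numerical improvement in small degrees.

The first ingredient is an estimate for the roots of $f$. Put $e(y):=\mathrm e^{2\pi iy}$, $K:=7d^2$, and
$$\mathcal V:=\Big\{(v_1,v_2):\frac1{12d}<v_1<\frac1{6d},\quad \frac1{4K}<\frac{v_2}{v_1}-1<\frac1{2K}\Big\}.$$
Given $(v_1,v_2)\in\mathcal V$, set $M_i:=x^{v_i}$ and $M:=M_1M_2$. Let $\mathcal M$ be the set of products $m_1m_2$ of primes with $M_i<m_i\leqslant 2M_i$.

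**Theorem 1.2.** *Let $0<\delta\leqslant\exp(-10^5d^8)$, $(v_1,v_2)\in\mathcal V$ and $\sqrt x\leqslant P\leqslant x$, with $x$ large. Let $b,r,h$ be integers with $1\leqslant b\leqslant x$ and $1\leqslant|h|\leqslant x^{3\delta}$. For all complex coefficients with $|\beta(m,\rho')|\leqslant1$,*
$$\sum_{\substack{P<p\leqslant2P\\ p\nmid b}}\ \sum_{\substack{\rho\bmod p\\ p\mid f(\rho)}}\Bigg|\sum_{\substack{m\in\mathcal M\\(m,b)=1}}\ \sum_{\substack{\rho'\bmod m\\ m\mid f(\rho')}}\beta(m,\rho')\,e\Big(\frac{h\nu}{bpm}\Big)\Bigg|\ll_f PMx^{-3\delta}.\tag{1.1}$$
*Here $p$ is prime, and $\nu$ is congruent to $r,\rho,\rho'$ modulo $b,p,m$ respectively.*

As in [16], we move an algebraic integer along a line $\alpha+\mathbb Z$. This produces a denominator $q$ that is constant on the line. The arguments of [16], [7], [4] and [8] need a convenient factorization of $q$. We eliminate $q$ instead, by taking a high moment and applying Karatsuba's method [18].

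The usual passage from Theorem 1.2 to large prime factors [16; lemma 2] yields only $\eta=\exp\{-O(d^8)\}$. Our second ingredient replaces that passage. We apply Chebyshev's identity *conditionally on the small prime factors* of $f(n)$, and we use the Delta-function to control the number of divisors that these primes generate.

For this we need two known estimates, valid for $x\geqslant16$:
$$\sum_{n\leqslant x}\Delta(n)\ll x(\log\log x)^{5/2},\tag{1.2}$$
$$\sum_{n\leqslant x}\Delta(n)^t\ll_{t,\varepsilon}x(\log x)^{2^t-t-1+\varepsilon}\qquad(t\geqslant1,\ \varepsilon>0).\tag{1.3}$$
The first is La Bretèche & Tenenbaum's refinement [6] of a theorem of Koukoulopoulos & Tao [19]. The second is due to Hall & Tenenbaum [14]. It is essential that (1.2) loses only a power of $\log\log x$. The earlier bound $x\exp\{O(\sqrt{\log\log x})\}$ of [5] would not give a polynomial dependence on $d$.

## 2. Roots of congruences: proof of Theorem 1.2

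### 2.1. Reductions

In this section, implied constants may depend on $f$. Put $T:=P^{1/d}$, so that
$$M_1<M_2\leqslant x^{1/(5d)},\qquad T\geqslant x^{1/(2d)}.\tag{2.1}$$
If $y$ is a rational number with denominator coprime to $m$, we write $e_m(y):=e(y'/m)$, where $y'$ is an integer congruent to $y$ modulo $m$.

Let $a$ be the leading coefficient of $f$, which we may assume positive. Let $\theta$ be a root of $f$, and let $\mathcal O$ be the ring of integers of $\mathbb Q(\theta)$. Subscripts on elements of this field denote conjugates.

Each pair $(p,\rho)$ in (1.1), with $0\leqslant\rho<p$, defines a prime ideal $\mathfrak p=(p,a\theta-a\rho)$ of norm $p$. Distinct pairs give distinct ideals. Fix an integral ideal in each ideal class. For one of these, say $\mathfrak c$, we have $\mathfrak{cp}=(\alpha)$. By the unit theorem we may arrange that $|\alpha_i|\asymp T$ for all $i$. It suffices to treat one ideal $\mathfrak c$, of norm $c_1$, and one sign of the norm $N\alpha$.

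Only $O(T^{d-1})$ of these $\alpha$ satisfy $|\alpha_i-\alpha_j|<1$ for some $i\ne j$. They contribute $O(PM/T)$, and we discard them. Each remaining $\alpha$ has a minimal polynomial $F$ of degree $d$. Put
$$\lambda:=1/F'(\alpha),\qquad D:=|\operatorname{disc}F|,\qquad q:=[\mathcal O:\mathbb Z[\alpha]],\qquad B:=aqb.$$
These quantities depend only on the class $\alpha+\mathbb Z$. We have $|\lambda_i|\leqslant1$, $q^2\mid D$ and $D\ll P^{d-1}$. In particular, $B\leqslant x^d$.

Only $O(1)$ primes exceeding $M_1$ divide $D$. We may therefore impose $(m,D)=1$ at the cost of an error $O(PM/M_1)$.

Euler's formula $1/F(X)=\sum_i\lambda_i/(X-\alpha_i)$ gives
$$\operatorname{Tr}(\lambda\mathbb Z[\alpha])\subset\mathbb Z,\qquad \frac1p=\epsilon c_1\operatorname{Tr}(\lambda/\alpha),$$
with a fixed sign $\epsilon$. Since $ac_1(\rho-\theta)/\alpha\in\mathcal O$, the number
$$y:=\epsilon c_1\operatorname{Tr}\Big(\frac{\lambda(\rho-\theta)}{\alpha}\Big)=\frac\rho p-\epsilon c_1\operatorname{Tr}\Big(\frac{\lambda\theta}\alpha\Big)$$
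belongs to $(aq)^{-1}\mathbb Z$. It is also $O(1)$.

Choose $0\leqslant j<b$ with $\rho+jp\equiv r\pmod b$. We may take $\nu=\rho+jp+bpw$, where $bpw\equiv\rho'-\rho-jp\pmod m$. Hence
$$e\Big(\frac{h\nu}{bpm}\Big)=e_m\Big(\frac{h(\rho'-\rho-jp)}{bp}\Big)+O\Big(\frac{|h|}M\Big).$$
Moreover,
$$\frac{h(\rho'-\rho-jp)}{bp}=\frac{\epsilon c_1h}{b}\operatorname{Tr}\Big(\frac{\lambda(\rho'-\theta)}\alpha\Big)-\frac zB,\qquad z:=aqh(y+j).$$
The integer $z$ is independent of $(m,\rho')$, and $z/B\ll|h|$. By reciprocity, $e_m(-z/B)=e_B(z/m)+O(|h|/M)$. Therefore
$$e\Big(\frac{h\nu}{bpm}\Big)=G_\alpha(m,\rho')\,e_B(z/m)+O\Big(\frac{|h|}M\Big),\tag{2.2}$$
where
$$G_\alpha(m,\rho'):=e_m\Big(\frac{\epsilon c_1h}{b}\operatorname{Tr}\Big(\frac{\lambda(\rho'-\theta)}\alpha\Big)\Big).$$
The error in (2.2) is acceptable. We define $G_{\alpha+t}$ by the same formula for every $t\in\mathbb Z$, giving it the value $0$ when $(m,N(\alpha+t))>1$.

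Our elements $\alpha$ lie in $O(T^{d-1})$ classes modulo $\mathbb Z$. Fix one of these elements in each class, and put
$$S(t,z):=\frac1M\sum_{\substack{m\in\mathcal M\\(m,bD)=1}}\ \sum_{\rho'}\beta(m,\rho')G_{\alpha+t}(m,\rho')\,e_B(z/m).$$
It now suffices to prove that, for any interval $I$ of length $O(T)$,
$$\sum_{t\in I}\ \max_{z\bmod B}|S(t,z)|\ll Tx^{-3\delta}.\tag{2.3}$$

### 2.2. Two lemmas

Put $\ell:=7K^4$. The first lemma follows the method of Karatsuba [18], in the form developed by Bourgain & Garaev [3].

**Lemma 2.1.** *Let $1\leqslant B\leqslant x^d$. The number $J$ of solutions of*
$$\frac1{n_1}+\dots+\frac1{n_\ell}\equiv\frac1{n_{\ell+1}}+\dots+\frac1{n_{2\ell}}\pmod B\tag{2.4}$$
*with $n_i\in\mathcal M$ and $(n_i,B)=1$ satisfies $J\ll\tau(B)M^{2\ell}/B$, where $\tau$ is the divisor function.*

*Proof.* We have
$$\frac{BJ}{M^{2\ell}}=\sum_{g\mid B}\ \sum_{\substack{z\bmod g\\(z,g)=1}}|E(z,g)|^{2\ell},\qquad E(z,g):=\frac1M\sum_{\substack{m\in\mathcal M\\(m,B)=1}}e_g(z/m).$$
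We show that each $g$ contributes $O(1)$. If $g\leqslant M_1$, this follows from $|E|\leqslant1$ and Parseval's formula, since the congruence $m\equiv m'\pmod g$ has $O(M^2/g)$ solutions.

Suppose that $g=x^w>M_1$. Put
$$k_i:=\lceil w/(2v_i)\rceil\leqslant K,\qquad \kappa_i:=\operatorname{dist}(w/2,v_i\mathbb Z)\qquad(i=1,2).$$
Consider the sums of $k_i$ reciprocals of primes in $]M_i,2M_i]$ not dividing $B$. They lie in $[0,k_i/M_i]$, and each value arises from at most $k_i!$ tuples. Two distinct values that are congruent modulo $g$ differ by at least $g/(2M_i)^{2k_i}$.

Let $\omega_i(y)$ be $M_i^{-k_i}$ times the number of tuples whose sum is congruent to $y$ modulo $g$. Then $\sum_y\omega_i(y)\leqslant1$ and
$$\max_y\omega_i(y)\ll M_i^{-k_i}+M_i^{k_i-1}/g\ll x^{-w/2-\kappa_i}.$$
Apply Hölder's inequality with exponent $k_2$ to the sum over $m_1$. Expand, interchange the summations, and apply it again with exponent $k_1$. For suitable $|\xi_i|\leqslant\omega_i$, we obtain
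$$|E(z,g)|^{k_1k_2}\leqslant\Big|\sum_{y_1,y_2\bmod g}\xi_1(y_1)\xi_2(y_2)e_g(zy_1y_2)\Big|\leqslant\sqrt g\,\|\omega_1\|_2\|\omega_2\|_2\ll x^{-(\kappa_1+\kappa_2)/2}.$$

The definition of $\mathcal V$ ensures that $|j_1v_1-j_2v_2|\geqslant v_1/(4K)$ for all integers $0\leqslant j_1,j_2\leqslant K$ that are not both zero. As $w>v_1$, it follows that $\kappa_1+\kappa_2\geqslant v_1/(4K)$. Thus
$$|E(z,g)|^{2\ell}\ll x^{-\ell v_1/(4K^3)}\leqslant x^{-d},$$
which suffices because $g\leqslant x^d$. $\square$

The second lemma is a form of the $q$-analogue of van der Corput's method; compare [16].

**Lemma 2.2.** *Let $n\geqslant1$, and let $\varpi,\varpi_1,\dots,\varpi_n\leqslant Q$ be primes with $\varpi_j\ne\varpi$ for all $j$. Let $\varphi,\varphi_1,\dots,\varphi_n$ be functions on $\mathbb Z$, of modulus at most $1$, with these respective periods.*

*Suppose that $\varphi(t)=e_\varpi(R(t))$ outside at most $d$ classes modulo $\varpi$. Here $R\in\mathbb F_\varpi(X)$ is non-zero, vanishes at infinity, and has at most $d$ poles in $\overline{\mathbb F}_\varpi$, all simple. Then, for every interval $I$,*
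$$\sum_{t\in I}\varphi(t)\varphi_1(t)\cdots\varphi_n(t)\ll_{n,d}|I|\,\varpi^{-1/2^{n+1}}+Q^2.$$

*Proof.* Replace $t$ by $t+\sum_jh_j\varpi_j$ and average over $0\leqslant h_j<\varpi$. The error is $O(Q^2)$.

For fixed $t$, the factor $\varphi_j$ does not depend on $h_j$, and $h_j\varpi_j$ runs through all classes modulo $\varpi$. After $n$ applications of the Cauchy–Schwarz inequality, the $2^n$-th power of the modulus of the average is therefore at most
$$\frac1{\varpi^{n+1}}\sum_{\mathbf k\in\mathbb F_\varpi^n}\Big|\sum_{y\in\mathbb F_\varpi}e_\varpi(R_{\mathbf k}(y))\Big|+O\Big(\frac1\varpi\Big),\qquad R_{\mathbf k}(X):=\sum_{\mathbf j\in\{0,1\}^n}(-1)^{|\mathbf j|}R(X+\mathbf j\cdot\mathbf k),$$
where poles are omitted from the sum.

Fix a pole $y_0$ of $R$. It is a simple pole of $R_{\mathbf k}$ unless $y_0+\mathbf j\cdot\mathbf k$ is a pole of $R$ for some $\mathbf j\neq\mathbf 0$. This excludes $O(\varpi^{n-1})$ vectors $\mathbf k$. For all others, Weil's bound for rational functions (see [2]) shows that the inner sum is $O(\sqrt\varpi)$. $\square$

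### 2.3. Completion of the proof

Expanding the power and summing over $z$, we get
$$\sum_{t\in I}\sum_{z\bmod B}|S(t,z)|^{2\ell}\leqslant\frac B{M^{2\ell}}\sum_{(n_i,\rho_i')}\Big|\sum_{t\in I}\ \prod_{i\leqslant\ell}G_{\alpha+t}(n_i,\rho_i')\prod_{i>\ell}\overline{G_{\alpha+t}(n_i,\rho_i')}\Big|,\tag{2.5}$$
where the $n_i$ satisfy (2.4). Each $n_i$ carries at most $d^2$ roots $\rho_i'$.

There are $O(M_1^\ell M_2^{2\ell})$ tuples for which no prime divides $n_1\cdots n_{2\ell}$ exactly once. They contribute $\ll BTM_1^{-\ell}\ll T/x$.

For any other tuple, let $\varpi$ be such a prime, dividing $n_j$ say. By the Chinese remainder theorem, the summand in (2.5) is a product of $4\ell$ functions of $t$ with prime periods. Exactly one of these periods is $\varpi$. Outside the zeros of $N(\alpha+t)$ modulo $\varpi$, the corresponding function equals $e_\varpi(R(t))$, where
$$R(X)=u\sum_{1\leqslant i\leqslant d}\frac{\lambda_i(\rho'_j-\theta_i)}{X+\alpha_i}\qquad(u\in\mathbb F_\varpi^*).$$
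This expression is read modulo a prime above $\varpi$ in a splitting field of $f$, and it defines an element of $\mathbb F_\varpi(X)$.

Since $\varpi\nmid aD\operatorname{disc}f$, the reductions of the $\alpha_i$ are distinct, those of the $\theta_i$ are distinct, and the $\lambda_i$ are units. As $d\geqslant2$, some $\rho_j'-\theta_i$ has non-zero reduction. Hence $R\ne0$.

Lemma 2.2, with $n=4\ell-1$, and (2.1) now bound the sum over $t$ by $O(TM_1^{-1/2^{4\ell}})$. By Lemma 2.1, the right-hand side of (2.5) is $\ll\tau(B)TM_1^{-1/2^{4\ell}}$. Hölder's inequality then gives (2.3), because $\tau(B)=x^{o(1)}$ and
$$\frac{v_1}{2\ell\,2^{4\ell}}\geqslant\frac4{2^{5\ell}}\geqslant4\delta.\qquad\square$$

## 3. Large prime factors: proof of Theorem 1.1

### 3.1. Reductions

Let $c_0\geqslant10^5$ be a sufficiently large absolute integer, and put
$$L:=c_0d^8,\quad\delta:=\mathrm e^{-L},\quad k:=L^2,\quad s:=L^{-3},\quad\eta:=L^{-125},\quad\gamma:=(k+2)\eta.$$
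Thus $\delta<\eta<d\gamma<s<1/(12d)$.

We pass to a limiting law for the sizes of the prime factors; compare [1]. Fix a smooth function $W$ supported in $[1,2]$, with $0\leqslant W\leqslant2$ and $\int W=1$. Choose $n$ with probability proportional to $W(n/x)$. List the numbers $\log p/\log x$, for $p\mid f(n)$ counted with multiplicity, in non-increasing order, and complete the list with zeros. This defines a random element of the compact space $[0,d+1]^{\mathbb N}$.

Take any limit in law along a sequence $x\to\infty$, and let $U$ be the multiset of its non-zero terms. The condition $\max U>1+\eta$ is open. It therefore suffices to prove that every such limit satisfies
$$\mathbb P(\max U>1+\eta)>\mathrm e^{-4k}.\tag{3.1}$$

Write $\Sigma A$ for the sum of the elements of $A$. Repeated elements of $U$ are regarded as distinct. For a function $g$ of finite subsets of $]0,\infty[$, put
$$\int g\,\mathrm d\mu:=\sum_{j\geqslant0}\frac1{j!}\int g(\{w_1,\dots,w_j\})\frac{\mathrm dw_1\cdots\mathrm dw_j}{w_1\cdots w_j}.$$
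We claim that $\Sigma U=d$ almost surely, and that
$$\mathbb E\sum_{A\subset U}g(A)=\int g\,\mathrm d\mu\tag{3.2}$$
whenever $g$ is non-negative or integrable and is supported on one of the following families:

(A) the sets $A$ with $\Sigma A<1$;

(B) the sets $\{u,v_1,v_2\}\cup A$ with $\frac12<u<1$, $(v_1,v_2)\in\mathcal V$, $A\subset\,]0,v_1[$ and $u+v_1+v_2+\Sigma A<1+2\delta$.

Let $\varrho(m)$ be the number of roots of $f$ modulo $m$. Classically (see [20]), $\varrho(p^j)\ll_f1$ and
$$\sum_{p\leqslant y}\frac{\varrho(p)\log p}p=\log y+O_f(1).$$
Consequently the primes $p\leqslant x^\varepsilon$ contribute $O_f(\varepsilon)+o(1)$ on average to $\log|f(n)|/\log x$. This proves that $\Sigma U=d$. Also, the probability that $p^2\mid f(n)$ for some $p\in[x^\varepsilon,x^{1-\varepsilon}]$ tends to $0$.

For each cardinality, (A) and (B) describe open regions. Fix a compact box in one of them. Let $Q$ run over the products of distinct primes whose normalized logarithms form a point of that box. To establish (3.2), it is enough to show that
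$$\sum_Q\Big\{\sum_{Q\mid f(n)}W(n/x)-\frac{x\varrho(Q)}Q\Big\}=o(x).\tag{3.3}$$
This is immediate in case (A).

In case (B), write $Q=bpm$, where $p$ corresponds to $u$ and $m$ to $(v_1,v_2)$. By Poisson summation, the expression in braces equals
$$\sum_{\substack{\nu\bmod Q\\Q\mid f(\nu)}}\ \sum_{h\ne0}\frac xQ\widehat W\Big(\frac{hx}Q\Big)e\Big(\frac{h\nu}Q\Big).$$
Since $Q\leqslant x^{1+2\delta}$, the terms with $|h|>x^{3\delta}$ are negligible. The functions $y\widehat W(\pm y)$ are Schwartz functions of $\log y$, so
$$\frac xQ\widehat W\Big(\frac{hx}Q\Big)=\frac1{|h|}\int_{\mathbb R}\psi_\pm(t)\Big(\frac{|h|x}{bpm}\Big)^{it}\mathrm dt$$
with $\psi_\pm\in L^1(\mathbb R)$. Split $p,m_1,m_2$ into dyadic ranges, and apply Theorem 1.2 for each $h$, $t$, $b$ and each root $r$ modulo $b$. As $b\leqslant x^{1+2\delta}/(PM)$ and $\varrho(b)\ll1$, the left-hand side of (3.3) is $\ll x^{1-\delta}(\log x)^4$. This proves the claim.

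From now on we use only these properties of $U$. All implied constants are absolute and independent of $c_0$.

### 3.2. Two lemmas

For a finite set $V$ and $z>0$, put
$$\Delta_z(V):=\max_{t\in\mathbb R}|\{A\subset V:t<\Sigma A\leqslant t+z\}|.$$
Adding a point to $V$ multiplies $\Delta_z(V)$ by a factor between $1$ and $2$. Let $\Pi$ be a Poisson process on $]0,\infty[$ with intensity $\mathrm du/u$.

**Lemma 3.1.** *For $z>0$ and $X\geqslant2$,*
$$\mathbb E\,\Delta_z(\Pi\cap[z,zX])\ll(\log X)^{5/2},\qquad\mathbb E\,\Delta_z(\Pi\cap[z,zX])^{3/2}\ll X^{1/3}.$$

*Proof.* By scale invariance we may take $z=1$. Let $t\in\{1,\frac32\}$. By Mertens' formula and the prime number theorem, there is a constant $c_2=0.92\ldots$ such that
$$a_p:=c_2\prod_{p'\leqslant p}\Big(1+\frac1{p'}\Big)=\log p+O\Big(\frac1{\log p}\Big).$$
The intervals $I_p:=\,]a_p/(1+1/p),a_p]$ partition $]c_2,\infty[$. Those with $p\leqslant y$ cover $[1,X]$, for some $y$ with $\log y\asymp X$.

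Put $N_p:=|\Pi\cap I_p|$, and let $\mathbf n$ be the product of the primes $p\leqslant y$ with $N_p\geqslant1$. For squarefree $n$ with $P^+(n)\leqslant y$,
$$\mathbb P(\mathbf n=n)=\frac1n\prod_{p\leqslant y}\Big(1+\frac1p\Big)^{-1}.$$
Keep one point in each occupied interval $I_p$ and move it to $\log p$. This shows that
$$\Delta_1(\Pi\cap[1,X])\leqslant2\Delta(\mathbf n)\prod_{p\mid\mathbf n}2^{N_p-1}\Big(1+O\Big(\frac1{\log p}\Big)\Big).$$
Conditionally on $\mathbf n$, the $t$-th power of the last product has mean at most $\prod_{p\mid\mathbf n}(1+\varepsilon_p)$, where $0\leqslant\varepsilon_p\ll1/\log p$. Expand this as a sum over the divisors of $\mathbf n$. Using $\Delta(mn)\leqslant\tau(m)\Delta(n)$ [15; lemma 61.1] and the convergence of $\sum_p\varepsilon_p/p$, we obtain
$$\mathbb E\,\Delta_1(\Pi\cap[1,X])^t\ll\frac H{\log y},\qquad H:=\sum_n{}^{*}\ \frac{\Delta(n)^t}n.$$
The asterisk restricts the sum to squarefree $n$ with $P^+(n)\leqslant y$.

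The same inequality gives
$$\sum_n{}^{*}\ \frac{\Delta(n)^t\log n}n\leqslant2^tH\sum_{p\leqslant y}\frac{\log p}p\ll H\log y.$$
Thus at least half of $H$ comes from $n\leqslant y^{O(1)}$. We conclude by partial summation from (1.2) and (1.3), since $2^{3/2}-\frac52<\frac13$. $\square$

The next lemma allows us to condition on the small points of $U$.

**Lemma 3.2.** *Let $0<a\leqslant s$ and $V:=U\cap[\delta,a]$, which is empty if $a<\delta$. Let $G$ be a function of finite sets with $0\leqslant G(A)\leqslant4^{|A|}$, vanishing when $|A|>k$.*

*Let $Y:=\sum_{B\subset U}y(B)$ be non-negative, where $y$ is $\mu$-integrable and is supported on sets $B$ that avoid $[\delta,a]$ and satisfy $\Sigma B<1-(k+1)a$. Then*
$$\mathbb E\,G(V)Y=\big\{\mathbb E\,G(\Pi\cap[\delta,a])+O(\mathrm e^{-k})\big\}\,\mathbb EY.$$

*Proof.* By Möbius inversion, $G(V)=\sum_{A\subset V}g(A)$ with $|g(A)|\leqslant5^{|A|}$. We have
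$$\Big|G(V)-\sum_{A\subset V,\ |A|\leqslant k}g(A)\Big|\leqslant6^{k+1}\binom{|V|}{k+1}.\tag{3.4}$$
Indeed, the left-hand side vanishes when $|V|\leqslant k$. Otherwise $G(V)=0$, and each $A$ in the sum lies in a subset of $V$ of size $k+1$.

By case (A) of (3.2), for $j\leqslant k+1$ and any bounded $g'$,
$$\mathbb E\Big(Y\sum_{A\subset V,\ |A|=j}g'(A)\Big)=\mathbb EY\cdot\mathbb E\sum_{A\subset\Pi\cap[\delta,a],\ |A|=j}g'(A).$$
Apply this to the truncated sum in (3.4) and to the majorant, and then use (3.4) for $\Pi\cap[\delta,a]$. The total error is at most $2(6L)^{k+1}\mathbb EY/(k+1)!\ll\mathrm e^{-k}\,\mathbb EY$. $\square$

For $a\leqslant s$, put
$$G_a:=\Delta_\delta(U\cap[\delta,a])\,\mathbf 1_{\{|U\cap[\delta,a]|\leqslant k\}}.$$
For every $Y$ as in Lemma 3.2, the two lemmas give
$$\mathbb E\,G_aY\ll L^{5/2}\,\mathbb EY.\tag{3.5}$$

### 3.3. Completion of the proof

Suppose that (3.1) fails. Put $Z:=U\cap[\delta,s]$. A *configuration* is a subset $\{u,v_1,v_2\}\cup A$ of $U$ such that
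$$(v_1,v_2)\in\mathcal V,\qquad A\subset Z,\qquad|A|\leqslant2L,\qquad1+\delta<u+v_1+v_2+\Sigma A<1+2\delta.$$
These conditions force $\frac12<u\leqslant1-\gamma$. Let $N$ be the number of configurations. We shall obtain incompatible bounds for $\mathbb EN$.

Given the other points, $u$ ranges over an interval of length $\delta$. Case (B) of (3.2) therefore yields
$$\mathbb EN\geqslant\delta\iint_{\mathcal V}\frac{\mathrm dv_1\mathrm dv_2}{v_1v_2}\sum_{j\leqslant2L}\frac{\{\log(s/\delta)\}^j}{j!}\gg\frac s{d^2}=\frac1{d^2L^3},\tag{3.6}$$
because the sum over $j$ is at least $s/(2\delta)$ by Markov's inequality.

Let $\mathcal B$ be the event that $|Z|>k$ or $\max U>1+\eta$. By case (A), $\mathbb P(|Z|>k)\leqslant L^{k+1}/(k+1)!\leqslant\mathrm e^{-4k}$. Since $U$ has at most $d/\delta$ points of size at least $\delta$, we always have $N\leqslant(1+d/\delta)^{2L+3}\leqslant\mathrm e^{3k}$. Hence
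$$\mathbb E\,N\mathbf 1_{\mathcal B}\ll\mathrm e^{-k}.\tag{3.7}$$

At most $d$ points of $U$ exceed $1-\gamma$. Write their number as $d-j$, and let $\sigma$ be the sum of all other points. If $j=0$, then $\sigma\leqslant d\gamma$ and so $N=0$. It remains to treat the events
$$\mathcal E_1:=\{j=1\}\smallsetminus\mathcal B,\qquad\mathcal E_2:=\{j\geqslant2\}\smallsetminus\mathcal B.$$

*Contribution of $\mathcal E_1$.* Suppose that $j=1$ and $N\geqslant1$. Let $1-w$ be the least point of $U$ exceeding $1-\gamma$. Then $\delta<\sigma-1\leqslant dw$, so $0<w<\gamma$.

The points of $U\cap\,]0,1-\gamma]$ omitted from a configuration have sum less than $dw$. Every configuration thus contains all the points in $]dw,1-\gamma]$, and
$$N\leqslant\Delta_\delta(U\cap[\delta,dw]).$$
Choose $R=\gamma/2^i$, with $i\geqslant1$, such that $R\leqslant w<2R$. Put
$$a:=R/(k+2),\qquad n_R:=|Z\cap\,]a,2dR]|,\qquad Y_R:=|U\cap\,]1-2R,1-R]|.$$
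On $\mathcal E_1$ we then have $N\leqslant G_a2^{n_R}$ and $Y_R\geqslant1$.

For each fixed $R$, (3.5) gives $\mathbb E\,G_aY_R\ll L^{5/2}R$. Next apply Lemma 3.2 to $Z$, with $Y=1$. By Lemma 3.1 and the independence of $\Pi$ on disjoint intervals,
$$\mathbb E\,G_a4^{n_R}\mathbf 1_{\{|Z|\leqslant k\}}\ll L^{5/2}(dk)^3.$$
Using the Cauchy–Schwarz inequality and summing over $R$, we obtain
$$\mathbb E\,N\mathbf 1_{\mathcal E_1}\ll L^{5/2}(dk)^{3/2}\gamma^{1/2}\ll L^8\eta^{1/2}.\tag{3.8}$$

*Contribution of $\mathcal E_2$.* If $\max U\leqslant1+\eta$, then $\sigma\geqslant j-d\eta$. Consequently, in all cases,
$$\mathbf 1_{\mathcal E_2}\leqslant\sigma-1+d\eta+\mathbf 1_{\{j=0\}}+\mathbf 1_{\{\max U>1+\eta\}}.\tag{3.9}$$
We multiply this by $G_\eta$ and take expectations. As $G_\eta\leqslant2^k$, the last term contributes $O(\mathrm e^{-k})$.

Let $Y'$ be the sum of the points of $U$ in $]0,\delta[\,\cup\,]\eta,1-\gamma]$. We have $\mathbb EY'\leqslant1$, and $\sigma\leqslant Y'+k\eta$ whenever $G_\eta\ne0$. Lemma 3.2, applied with $Y=Y'$ and with $Y=1$, shows that
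$$\mathbb E\,G_\eta(\sigma-1+d\eta)\leqslant(k+d)\eta\,\mathbb EG_\eta+O(\mathrm e^{-k}).$$
This is the conditional form of Chebyshev's identity.

For the event $j=0$ we use a Brun–Hooley majorant (see [13]). Put $I:=\lfloor2\log(1/(d\gamma))\rfloor$ and
$$n_i:=|U\cap\,]\mathrm e^{-(i+1)/2},\mathrm e^{-i/2}]|,\qquad Y'':=\prod_{5\leqslant i<I}\Big\{1-n_i+\binom{n_i}2\Big\}.$$
Each factor is non-negative. If $j=0$, all the $n_i$ involved vanish, so $\mathbf 1_{\{j=0\}}\leqslant Y''$.

The sets occurring in the expansion of $Y''$ avoid $[\delta,\eta]$, and their sums are at most $2\sum_{i\geqslant5}\mathrm e^{-i/2}<\frac12$. Hence (3.5) applies, and case (A) gives
$$\mathbb EY''=(5/8)^{I-5}\ll(d\gamma)^{9/10}.$$
Inserting these estimates into (3.9), we find
$$\mathbb E\,G_\eta\mathbf 1_{\mathcal E_2}\ll L^{5/2}(d\gamma)^{9/10}.\tag{3.10}$$

We now bound $N$ outside $\mathcal B$. There are $O(d^5)$ choices for $(u,v_1,v_2)$ in $U$. For each choice, the sum of $A\cap\,]\eta,s]$ lies in a fixed interval of length $\delta+k\eta$. Once this part of $A$ is chosen, there are at most $G_\eta$ choices for the rest. Therefore
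$$N\ll d^5k\,G_\eta\Delta^*,\qquad\Delta^*:=\Delta_\eta(U\cap\,]\eta,s]).$$
Apply Lemma 3.2 to $Z$ once more. By independence and both parts of Lemma 3.1,
$$\mathbb E\,G_\eta(\Delta^*)^{3/2}\mathbf 1_{\{|Z|\leqslant k\}}\ll L^{5/2}\eta^{-1/3}.$$
Hölder's inequality for the measure $G_\eta\,\mathrm d\mathbb P$, together with (3.10) and $d\gamma\ll L^3\eta$, gives
$$\mathbb E\,N\mathbf 1_{\mathcal E_2}\ll d^5kL^{5/2}\eta^{-2/9}(d\gamma)^{3/10}\ll d^5L^{27/5}\eta^{7/90}.\tag{3.11}$$

Finally, combine (3.6), (3.7), (3.8) and (3.11). Since $\eta=L^{-125}$,
$$\frac1{d^2L^3}\ll\mathrm e^{-k}+L^8\eta^{1/2}+d^5L^{27/5}\eta^{7/90}\ll\frac{d^5}{L^{43/10}}.$$
Thus $L^{13/10}\ll d^7\leqslant L$, which is false when $c_0$ is large enough. This proves (3.1). As $\eta=c_0^{-125}d^{-1000}$ and $k=c_0^2d^{16}$, Theorem 1.1 follows. $\square$
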